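\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,geometry}

\title{On the tameness of Galois coverings in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{remark}
\newtheorem{ex}[lem]{Example}
\renewcommand{\qedsymbol}{$\blacksquare$}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\rad}{rad}
\def\M{\mathcal{M}}
\def\X{\mathbf{X}}

\begin{document}
\maketitle

\begin{abstract}
Let $R\to A$ be a Galois covering with group $G$ of a finite dimensional algebra over an algebraically closed field. If the characteristic is not $2$, we prove that $A$ is tame if and only if $R$ is tame, with no hypothesis on $G$. In characteristic $2$, where this is known to fail, we prove that $A$ is tame if and only if $R$ and its quotients by the subgroups of order $2$ are tame. When $A$ is tame, each indecomposable $A$-module is a direct summand of a module induced from a cyclic subgroup of $G$.
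\end{abstract}

\section*{Introduction}

Let $A$ be a basic finite dimensional algebra over an algebraically closed field $k$ of characteristic $p\geqslant0$. Covering theory (\cite{BG,Ga}) studies $A$ by writing it as the quotient $R/G$ of a locally bounded category $R$ by a group $G$ which acts freely on the objects. For instance, each presentation $A\simeq kQ/I$ has a universal cover, with group $\pi_1(Q,I)$ (\cite{MP}). This group depends on the presentation. Le Meur (\cite{LM}) compared the possible groups by means of the embeddings $\Hom(\pi_1(Q,I),k^+)\hookrightarrow \mathrm{HH}^1(A)$ of \cite{AP}. For triangular algebras, he showed that their images account for all the diagonalizable subalgebras of $\mathrm{HH}^1(A)$ (see \cite{BR} for arbitrary algebras). These groups matter because one hopes to read the representation type of $A$ from $R$, which is often much simpler. For finite representation type this is always possible (\cite{Ga,MP2}).

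For tame type, Dowbor and Skowro\'nski proved that $R$ is tame whenever $A$ is, and they proved the converse under finiteness conditions on the supports of modules (\cite{DS1,DS2}). Other classes of coverings are treated in \cite{Sk,PS}. The converse for torsion-free groups is the main result of a preprint of Drozd and Ovsienko (\cite{DO}), and Drozd announced it for all groups without elements of order $p$ (\cite{Dr2}). Some hypothesis is necessary: Geiss and de la Pe\~na (\cite{GP}) found a wild algebra in characteristic $2$ which has a tame covering with group of order $2$.

We know of no general positive result for groups having elements of order $p$. In that case one cannot average over stabilisers, and their group algebras are usually wild. Yet such groups occur naturally. If $p>0$, the image of an additive character of $\pi_1(Q,I)$ is an elementary abelian $p$-group, so the diagonalizable classes of \cite{LM} define coverings of exactly this kind. Our main result says that a single involution in characteristic $2$ is the only possible obstruction.

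\begin{Thm}\label{thm1}
Let $R\to A=R/G$ be a Galois covering with an arbitrary group $G$.
\begin{enumerate}
\item[$(i)$] If $p\neq2$, then $A$ is tame if and only if $R$ is tame.
\item[$(ii)$] If $p=2$, then $A$ is tame if and only if $R$ is tame and $R/C$ is tame for every subgroup $C\subseteq G$ of order $2$.
\end{enumerate}
\end{Thm}

In particular, for $p\neq 2$, the universal covers of the different presentations of $A$ are either all tame or all wild, however different their groups may be. This fails for $p=2$ (Example~\ref{exGP}). The proof also shows where the $A$-modules come from.

\begin{Thm}\label{thm2}
Assume that $A=R/G$ is tame.
\begin{enumerate}
\item[$(i)$] Every indecomposable $A$-module is a direct summand of the push-down of a finite dimensional $R/U$-module, where $U\subseteq G$ is a cyclic subgroup which is trivial, infinite, or a $p$-group.
\item[$(ii)$] If a finite dimensional indecomposable $R$-module $B$ is fixed, up to isomorphism, by an element of order $p$, then $\tau B\simeq B$.
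\end{enumerate}
\end{Thm}

For groups without elements of order $p$, these statements fall within the results of \cite{DO,Dr2}. We do not use those results. The new case is the modular one, and its core is the case of a finite $p$-group. There, an indecomposable module either is a push-down or leads to a one-parameter family whose parameter has a degree $g\neq 1$. We show that such a family has no special value apart from $0$. If $g$ has order at least $3$, a special value would make $R$ wild. If $g$ has order $2$, it would make $R/\langle g\rangle$ wild. An induction on the dimension then places the module in a homogeneous tube.

Several tools come from earlier work. The reduction of bimodule problems is that of \cite{Dr1,CB2}, and running it with a grading is the idea of \cite{DO}. The study of pull-ups through their summands and their finite restrictions is due to \cite{DS1,DS2}. Proposition~\ref{vc} is a version, for groups with torsion, of Dowbor's theorem on stabilisers (\cite{Do}). The treatment of involutions was suggested by the link between the cuspidal cubic and the coadjoint action of a Borel subgroup (\cite{BD}), and it uses a count of commuting matrices in the spirit of \cite{Hi}.

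Section~1 fixes the terminology and gives the basic lemmas. Section~2 deals with the infinite dimensional summands of a pull-up. Section~3 sets up the graded reduction, and Section~4 applies it to $p$-groups. The two theorems are proved in Section~5.

\section{Preliminaries}

\subsection{Coverings and modules}
Let $R$ be a locally bounded $k$-category. Two objects are \emph{neighbours} if there is a non-zero morphism between them. An \emph{$R$-module} is a contravariant $k$-linear functor with finite dimensional values. It is \emph{finite} if its support is finite. A set $W$ of objects is viewed as a full subcategory, and $M|_W$ denotes the restriction of $M$. If the support of a direct summand of $M|_W$ has all its neighbours in $W$, then this summand extends by zero to a direct summand of $M$.

Let $G$ act on $R$, freely on the objects and with finitely many orbits, and let $A=R/G$. For a subgroup $U$, an $R/U$-module is the same as an $R$-module $M$ with compatible isomorphisms $M(x)\to M(ux)$, $u\in U$. An $A$-module $M$ restricts to an $R/U$-module $\Res_UM$. A finite $R/U$-module $X$ has a push-down $\Ind_UX=\bigoplus_{\gamma\in G/U}\gamma X$. The functor $\Ind_U$ is left and right adjoint to $\Res_U$. We write $\Ind$ for $\Ind_1$. It commutes with the Auslander--Reiten translation $\tau$ (\cite{Ga}). The \emph{stabiliser} of an $R$-module is the stabiliser of its isomorphism class.

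\subsection{Tameness}
A finite dimensional algebra $C$ is \emph{tame} if, in each dimension, its indecomposable modules all occur in finitely many families $N\otimes_{k[x]}k[x]/(x-\lambda)$, where $N$ is a bimodule which is free of finite rank over $k[x]$. Otherwise, by Drozd's theorem (\cite{Dr1,CB1}), it is \emph{wild}: tensoring with some bimodule, free of finite rank over $k\langle a,b\rangle$, preserves indecomposability and isomorphism classes. A locally bounded category is tame if all its finite full subcategories are. We shall use \cite[Theorem~D]{CB1}: \emph{over a tame algebra, all but finitely many indecomposable modules $M$ of a given dimension satisfy $\tau M\simeq M$.}

\begin{lem}\label{count}
Let $C$ be a tame algebra and $T$ a variety. Consider a constructible relation, invariant under isomorphisms, between the points of $T$ and the $C$-modules of bounded dimension. Call the modules related to $t$ the \emph{cores} of $t$. Assume that every point has a core with at most $e$ indecomposable summands, and that the points with a given core form a set of dimension at most $c$. Then $\dim T\leqslant c+e$. The same holds for morphisms between projective modules in place of modules.
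\end{lem}
\begin{proof}
The direct sums of at most $e$ indecomposables of bounded dimension occur in a family $(N_s)_{s\in S}$ with $\dim S\leqslant e$. The set of pairs $(t,s)$ such that $N_s$ is a core of $t$ is constructible. It maps onto $T$, and its fibres over $S$ have dimension at most $c$. For the last assertion, note that a morphism between projective modules is determined up to isomorphism by its source, its target and its cokernel.
\end{proof}

Except once, we shall have a constructible family $(Z_t)_{t\in T}$, the core of $t$ will be $Z_t$, and $e$ will be a bound for $\dim Z_t$. The first application is well known (see \cite{DS1}).

\begin{lem}\label{up}
If $A$ is tame, then $R/U$ is tame for every subgroup $U$.
\end{lem}
\begin{proof}
Suppose not. Extending modules from a wild finite subcategory, we get, for every $s$, a family of $R/U$-modules $X_t$ of dimension $O(s)$, supported in a fixed finite set. It is indexed by the pairs $t$ of $s\times s$ matrices, and $X_t\simeq X_{t'}$ only if $t$ and $t'$ are conjugate. As $X_t$ is a direct summand of $\Res_U\Ind_UX_t$, the module $\Ind_UX_t$ determines $X_t$ up to finitely many possibilities. Lemma~\ref{count} gives $2s^2\leqslant s^2+O(s)$, which is absurd.
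\end{proof}

\subsection{Atoms}
Every $R$-module is a direct sum of indecomposable modules with local endomorphism rings (\cite[\S2]{DS2}). By Azumaya's theorem this decomposition is unique. We call the summands \emph{atoms}. The atoms of an $R/U$-module are those of the underlying $R$-module. If $L$ is indecomposable, an endomorphism $e$ of $L$ has a single eigenvalue $\chi(e)$, the same on all the non-zero spaces $L(x)$. The map $\chi\colon\End(L)\to k$ is the quotient by the radical.

\begin{lem}\label{local}
Let $L,N$ be $R$-modules and let $W$ be a finite set of objects.
\begin{enumerate}
\item[(a)] There is a finite set $W'\supseteq W$ such that each morphism $L|_{W'}\to N|_{W'}$ agrees on $W$ with a morphism $L\to N$.
\item[(b)] Assume that $L$ is indecomposable and non-zero on $W$. If $W'$ is finite and large enough, then exactly one summand in a decomposition of $L|_{W'}$ into indecomposables is non-zero on $W$.
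\item[(c)] Two indecomposable modules which are isomorphic on every finite set are isomorphic.
\item[(d)] If $L$ is an atom of an $A$-module, then the stabiliser of $L$ has finitely many orbits on the support of $L$.
\end{enumerate}
\end{lem}
\begin{proof}
The space $\Hom(L,N)$ is the inverse limit of the finite dimensional spaces $\Hom(L|_{W'},N|_{W'})$, whence (a). By (a), an idempotent of $L|_{W'}$ has a single eigenvalue on $W$, whence (b). In (c), part (a) gives morphisms $L\to N\to L$ whose composition is the identity on some non-zero space $L(x)$, hence is invertible. In (d), all the translates of $L$ are atoms. So, up to isomorphism, only finitely many of them are non-zero at a given object.
\end{proof}

\begin{lem}\label{average}
Let $\mathcal S$ be a set of isomorphism classes of indecomposable $R$-modules. Assume that $\mathcal S$ is stable under a subgroup $H$ and that $\gamma\mathcal S\cap\mathcal S=\emptyset$ for $\gamma\notin H$. Let $U\subseteq H$ have finite index, non-zero in $k$. Let $M$ be an indecomposable $A$-module such that $\Res_UM=X\oplus Y$, where $X$ is a non-zero finite $R/U$-module with all its atoms in $\mathcal S$, and $Y$ has no atom in $\mathcal S$. Then $M$ is a direct summand of $\Ind_UX$.
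\end{lem}
\begin{proof}
Let $e$ be the projection onto $X$. The sum $\tilde e=\sum_{\gamma\in G/U}\gamma e\gamma^{-1}$ is finite at each object. It is an endomorphism of the $A$-module $M$, and it factors through $\Ind_UX$. Let $B$ be an atom of $X$, and let $i\colon B\to M$ and $\pi\colon M\to B$ be any $R$-morphisms. For $\gamma\in H$, the module $B$ is not an atom of $\gamma Y$, so $\chi(\pi\gamma e\gamma^{-1}i)=\chi(\pi i)$. For $\gamma\notin H$, it is not an atom of $\gamma X$, so $\chi(\pi\gamma e\gamma^{-1}i)=0$. Thus $\chi(\pi\tilde e^{\,n}i)=[H:U]^n\chi(\pi i)$ for all $n$. Hence $\tilde e$ is not nilpotent, and so it is invertible.
\end{proof}

\section{Infinite atoms}

In this section $R$ is tame, $M$ is an $A$-module, and $L$ is an atom of $M$ with infinite support. We write $H$ for the stabiliser of $L$. It is infinite by Lemma~\ref{local}(d).

Both proofs below have the same pattern. Let $V=k^{2s}$. To each $5$-tuple $\mathbf U=(U_1,\ldots,U_5)$ of $s$-dimensional subspaces of $V$ we attach a module $Z_{\mathbf U}$ of dimension $O(s)$, over a finite subcategory which does not depend on $s$. We show that $Z_{\mathbf U}$ determines the $GL(V)$-orbit of $\mathbf U$. Then Lemma~\ref{count} gives $5s^2\leqslant4s^2+O(s)$, a contradiction.

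\begin{prop}\label{vc}
The group $H$ has an infinite cyclic subgroup of finite index.
\end{prop}
\begin{proof}
We work in the support of $L$, viewed as a graph in which neighbours are joined by an edge. This graph is connected and locally finite, and $H$ acts freely on it with finitely many orbits. Let $B(x,r)$ denote a ball. By Lemma~\ref{local}(a) there is $r\geqslant1$ such that, for every $x$, each endomorphism $e$ of $L|_{B(x,r)}$ agrees on $B(x,1)$ with an endomorphism of $L$. Let $\chi_x(e)$ be the eigenvalue of $e$ on $L(x)$. Then $\chi_x$ is an algebra homomorphism. Moreover $\chi_x(e)=\chi_{x'}(e)$ if $x,x'$ are neighbours and $e$ is defined on both balls.

Fix $x_0$. Suppose that some sphere centred at $x_0$ contains points $x_1,\ldots,x_5$ at mutual distances greater than $2r+2$. Let $\Pi_i$ be the $r$-neighbourhood of a geodesic from $x_0$ to $x_i$. Let $L_i$ be the submodule generated by $L(x_i)$, which is supported in $B(x_i,1)$. If $z$ lies on the $i$-th geodesic and $j\neq i$, then $z$ is at least as far from $x_j$ as from $x_i$, so its distance to $x_j$ exceeds $r+1$. Hence $L_j$ vanishes on $\Pi_i$. In particular all the $L_j$ vanish on $B(x_0,r)$. Let $Z_{\mathbf U}$ be the restriction to $\bigcup_i\Pi_i$ of
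\[(L\otimes V)\Big/\sum\nolimits_iL_i\otimes U_i.\]

Let $\theta\colon Z_{\mathbf U}\to Z_{\mathbf U'}$ be an isomorphism. On $B(x_0,r)$ it is an automorphism of $L\otimes V$. Applying $\chi_{x_0}$ to its entries gives $\bar\theta\in GL(V)$. Let $v\in U_i$, and let $\xi$ be a linear form on $V$ which vanishes on $U_i'$. Then $e\colon l\mapsto(1\otimes\xi)\theta(l\otimes v)$ is a well defined endomorphism of $L|_{\Pi_i}$, and it vanishes at $x_i$. So $\xi(\bar\theta v)=\chi_{x_0}(e)=\chi_{x_i}(e)=0$. Thus $\bar\theta\mathbf U=\mathbf U'$, which is the announced contradiction.

Therefore each sphere centred at $x_0$ is covered by four balls of radius $2r+2$. So the spheres have bounded size, and $H$ is a finitely generated group of linear growth. Such a group is virtually cyclic (\cite{WD}).
\end{proof}

Let $U=\langle g\rangle\subseteq H$ be infinite cyclic of finite index, and let $\Lambda=k[x,x^{-1}]$. The choice of an isomorphism $gL\simeq L$ makes $L$ a finite $R/U$-module. We view $\Lambda$-modules as representations of $U$. If $V$ is a finite dimensional $\Lambda$-module, then $L\otimes V$ is a finite $R/U$-module for the diagonal action.

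\begin{prop}\label{line}
We have $\Res_UM\simeq(L\otimes V)\oplus Y$, where $V$ is a non-zero finite dimensional $\Lambda$-module and $L$ is not an atom of $Y$.
\end{prop}
\begin{proof}
Let $N$ be the $R$-module underlying $M$. The morphisms from or to $L$ do not change if we restrict to the support of $L$ and its neighbours. This set has the form $\bigsqcup_{j\in\mathbb Z}g^j\Omega$ with $\Omega$ finite. We call $j$ the \emph{position} of the objects of $g^j\Omega$. The positions of two neighbours differ by at most some constant $w$.

\emph{Negligible morphisms.} Let $\widehat\Lambda$ be the module of all series $\sum_{j\in\mathbb Z}c_jx^j$. It is the dual of $\Lambda$, so it is injective. The $\Lambda$-module $\Hom_R(L,N)$ is the kernel of a matrix over $\Lambda$ acting on a finite power of $\widehat\Lambda$. By the Smith normal form, after a change of coordinates over $\Lambda$, this kernel is $\widehat\Lambda^b\oplus F$. Here $F$ is a finite direct sum of solution spaces of non-zero linear recurrences. Call the elements of $\widehat\Lambda^b$ \emph{negligible}.

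A solution of a recurrence which vanishes on a long enough interval is zero. This has two consequences. First, there is $c$ such that a morphism which vanishes on the positions $[j-c,j+c]$, for some $j$, is negligible. Second, a morphism is negligible if and only if it agrees on each finite set with a finitely supported morphism. So the negligible morphisms form an $\End(L)$-submodule of finite codimension. They lie in
\[\rad(L,N)=\{f\mid\chi(hf)=0\text{ for all }h\colon N\to L\}.\]

\emph{Every $f\in\rad(L,N)$ is negligible.} Suppose not. Choose $f$ generating a simple $\End(L)$-submodule of $\rad(L,N)$ modulo the negligible morphisms. Choose a linear form $\rho$ on $\Hom_R(L,N)$ which kills the negligible morphisms and satisfies $\rho(f)=1$. Then $\rho(fe)=\chi(e)$ for $e\in\End(L)$, and so $\rho(fhf)=0$ for $h\colon N\to L$.

Let $I_j$ be the set of objects with position in $[j-r,j+r]$. By Lemma~\ref{local}(a) and periodicity, we may choose $r>c$ such that each morphism $L\to N$, $N\to L$ or $L\to L$ defined on $I_j$ agrees with a global one on the positions $[j-c-1,j+c+1]$. So $\rho$ induces a linear form $\rho_j$ on $\Hom(L|_{I_j},N|_{I_j})$, with three properties:
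\begin{enumerate}
\item[--] $\rho_j$ and $\rho_{j+1}$ agree on the morphisms defined on $I_j\cup I_{j+1}$;
\item[--] $e\mapsto\rho_j(fe)$ is an algebra homomorphism on $\End(L|_{I_j})$;
\item[--] $\rho_j(fhf)=0$ for all $h\colon N|_{I_j}\to L|_{I_j}$.
\end{enumerate}
Put $j_i=i(2r+w+1)$ for $0\leqslant i\leqslant5$. For $i\geqslant1$, let $L_i\subseteq L$ and $N_i\subseteq N$ be the submodules generated by the values on $I_{j_i}$. They vanish on $I_{j_h}$ for $h\neq i$. Let $Z_{\mathbf U}$ be the restriction to the positions $[-r,j_5+r]$ of
\[\Big(L\otimes V\oplus\bigoplus\nolimits_iN_i\otimes U_i\Big)\Big/\big\langle\, l\otimes v-f(l)\otimes v\mid l\in L_i,\ v\in U_i,\ 1\leqslant i\leqslant5\,\big\rangle.\]
The map $f\otimes1$ and the inclusions define a morphism $\eta\colon Z_{\mathbf U}\to N\otimes V$.

Let $\theta\colon Z_{\mathbf U}\to Z_{\mathbf U'}$ be an isomorphism. On $I_0$ it is an automorphism of $L\otimes V$. Applying $\rho_0(f-)$ to its entries gives $\bar\theta\in GL(V)$. Let $v\in U_i$, and let $\xi$ be a linear form which vanishes on $U'_i$. Consider the morphism $h\colon l\mapsto(1\otimes\xi)\eta'\theta(l\otimes v)$ from $L$ to $N$, defined on the positions $[-r,j_5+r]$. We have $\rho_0(h)=\xi(\bar\theta v)$. On $I_{j_i}$, the map $l\mapsto l\otimes v\in Z_{\mathbf U}$ begins with $f$, because $v\in U_i$. On the same set, $(1\otimes\xi)\eta'$ ends with $f$, because $\xi(U_i')=0$. So $h=fh'f$ on $I_{j_i}$, and $\rho_0(h)=\rho_{j_i}(h)=0$. Thus $\bar\theta\mathbf U=\mathbf U'$, a contradiction.

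\emph{Splitting.} We have shown that $\rad(L,N)$ is an injective $\Lambda$-module of finite codimension. Since $R^{op}$ is tame, the same holds for $\rad(N,L)$ by duality. The quotients $V=\Hom_R(L,N)/\rad(L,N)$ and $\Hom_R(N,L)/\rad(N,L)$ are non-zero, and they are dual to each other through $\chi$. Choose $\Lambda$-linear sections of the two quotient maps. They give morphisms of $R/U$-modules $L\otimes V\to\Res_UM\to L\otimes V$, whose composition is the identity modulo the radical of $\End(L)$. So $L\otimes V$ splits off. The complement has no atom $L$, because $\dim V$ is the multiplicity of $L$ in $N$.
\end{proof}

\section{Reduction of graded bimodule problems}

In this section $G$ is finite, and we make no tameness assumption. Choosing one object in each orbit grades $A$ by $G$. The radical is homogeneous, and the $R$-modules are the graded $A$-modules. We call an indecomposable $A$-module \emph{ordinary} if it has the form $\Ind B$, where $B$ is indecomposable with trivial stabiliser.

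\subsection{Problems}
A \emph{problem} $(\Gamma,\M,d)$ consists of:
\begin{enumerate}
\item[--] a finite dimensional $G$-graded category $\Gamma=\bigoplus_ck1_c\oplus J$, where $J$ is a homogeneous nilpotent ideal; the objects $c$ are called \emph{vertices};
\item[--] a finite dimensional graded $\Gamma$-bimodule $\M$;
\item[--] a derivation $d\colon\Gamma\to\M$ which preserves degrees.
\end{enumerate}
For families $V=(V_c)$ and $V'=(V'_c)$ of finite dimensional vector spaces, we put $\Gamma(V,V')=\bigoplus_{c,c'}\Gamma(c,c')\otimes\Hom_k(V_c,V'_{c'})$, and we define $\M(V,V')$ likewise. A \emph{representation} is a pair $(V,\mu)$ with $\mu\in\M(V,V)$. Given two representations, consider
\[\delta\colon\Gamma(V,V')\to\M(V,V'),\qquad\delta\theta=d\theta+\mu'\theta-\theta\mu.\]
The kernel of $\delta$ is the space of morphisms. The cokernel is denoted by $E((V,\mu),(V',\mu'))$. We write $\theta^0_c\colon V_c\to V'_c$ for the coefficient of $1_c$ in $\theta$. Then $\theta$ is invertible if and only if all the $\theta_c^0$ are. A vertex is identified with the one dimensional representation at that vertex with $\mu=0$.

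Assume that the spaces $V_c,V'_c$ are graded. If $\alpha$ has degree $g$ and $\varphi$ maps the component of degree $h$ to that of degree $h'$, then $\alpha\otimes\varphi$ is given the degree $h'^{-1}gh$. A representation is \emph{graded} if $\mu$ has degree $1$.

In the \emph{initial} problem, $\Gamma$ is the disjoint union of two copies of $A$, the bimodule $\M$ is $A$, going from the first copy to the second, and $d=0$. Its representations are the morphisms $P_1\to P_0$ between projective $A$-modules. Its graded representations are the same over $R$. We write $E_0$ for the functor $E$ of this problem. We put $Y_1=(A\to0)$ and $Y_0=(0\to A)$.

\subsection{Reduction}
Assume that $\M\neq0$. Choose a homogeneous subbimodule $\M'\supseteq J\M+\M J$ of codimension one, and a homogeneous element $\omega\in\M(a,a')$, of degree $g$, outside $\M'$. For a representation $(V,\mu)$, write $\mu\equiv\omega\otimes x$ modulo $\M'$, with $x\colon V_a\to V_{a'}$. Consider the problem $(\Gamma,\M/\M',d)$.

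If $d(\Gamma)\not\subseteq\M'$, choose $\alpha\in J(a,a')$ with $d\alpha\equiv\omega$. Then $1+\alpha\otimes x$ is an isomorphism from $(V,\omega\otimes x)$ to $(V,0)$. If $d(\Gamma)\subseteq\M'$, then $\theta$ is a morphism if and only if $\theta^0$ commutes with $x$. So the indecomposable representations are the vertices, together with
\begin{enumerate}
\item[--] the identity map $k\to k$, if $d(\Gamma)\subseteq\M'$ and $a\neq a'$;
\item[--] the Jordan blocks, if $d(\Gamma)\subseteq\M'$ and $a=a'$.
\end{enumerate}
We call them \emph{admissible}, except for the Jordan blocks with non-zero eigenvalue when $g\neq1$. An admissible representation can be graded, and the radical of its endomorphism algebra is then homogeneous.

Let $(V_i,\mu_i=\omega\otimes x_i)$ be finitely many pairwise non-isomorphic graded admissible representations. The \emph{reduced} problem has the indices $i$ as vertices, and
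\[\Gamma^*(i,j)=\{\theta\in\Gamma(V_i,V_j)\mid\delta\theta\in\M'(V_i,V_j)\},\qquad\M^*(i,j)=\M'(V_i,V_j),\qquad d^*=\delta.\]
Consider the functor $(W,\nu)\mapsto(\bigoplus V_i\otimes W_i,\ \bigoplus\mu_i\otimes1+\nu)$. It preserves gradings. It is fully faithful, because the equation defining a morphism, read modulo $\M'$, says that its entries lie in $\Gamma^*$. Its essential image consists of the representations which become sums of copies of the $(V_i,\mu_i)$ modulo $\M'$. Indeed, any invertible $\theta$ transports $\mu$ to $(\theta\mu-d\theta)\theta^{-1}$.

\begin{prop}\label{reduce}
Let $Z$ be an indecomposable $A$-module which is not ordinary. After a finite number $l$ of reductions, one obtains a problem $(\Gamma,\M,d)$ such that:
\begin{enumerate}
\item[(a)] up to isomorphism, its representations include the minimal projective presentation of $Z$, and the morphisms $Y_1$, $Y_0$ and $1_A$;
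\item[(b)] $\M=k\omega\oplus\M'$, where $\M'$ is a homogeneous subbimodule containing $J\M+\M J+d(\Gamma)$, and $\omega\in\M(a,a)$ has degree $g\neq1$;
\item[(c)] for the presentation of $Z$, the operator $x$ has an eigenvalue $\lambda\neq0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $(V,\mu)$ be the direct sum of the four morphisms in (a). Delete the vertices at which $V$ vanishes. If $\M\neq0$ and all the summands of $(V,\mu)$ modulo $\M'$ are admissible, reduce with respect to these summands, and repeat. The number $\dim\M(V,V)$ decreases at each step.

If we reach $\M=0$, the presentation of $Z$ is a vertex $c$. It is graded, and its endomorphism algebra $k1_c\oplus J(c,c)$ has no homogeneous unit of degree $\neq1$. Then $Z$ is ordinary, which is excluded. So the process stops at a non-admissible Jordan block. By $(P_2)$ below, this block belongs to the presentation of $Z$.
\end{proof}

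\subsection{Properties of the final problem}
Keep the notation of Proposition~\ref{reduce}. Each vertex $c$ stands for a graded morphism between projective modules, and for a representation of each intermediate problem. So there are chains
\[\Gamma_0(c,c')\supseteq\cdots\supseteq\Gamma_l(c,c')=\Gamma(c,c'),\qquad\M_0(c,c')\supseteq\cdots\supseteq\M_l(c,c')=\M(c,c'),\]
and $d$ is the restriction of the map $\delta\colon\Gamma_0\to\M_0$ of the initial problem. By construction:
\begin{enumerate}
\item[$(P_1)$] $\M_{j+1}$ is a $\Gamma_j$-subbimodule of $\M_j$, we have $d(\Gamma_j)\subseteq\M_j$, and $\Gamma_{j+1}=\{\theta\in\Gamma_j\mid d\theta\in\M_{j+1}\}$.
\end{enumerate}
Hence $\beta(c,c')=\dim(\M_0/\M)(c,c')-\dim(\Gamma_0/\Gamma)(c,c')$ is non-negative. Extend $\beta$ bilinearly to dimension vectors. The spaces of morphisms are the same in the initial and the final problem, so
\begin{equation}\label{beta}
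\dim E_0(-,-)=\dim E(-,-)+\beta(-,-).
\end{equation}

Let $\Psi$ be the functor which sends $(V,\mu)$ to the $k[x]$-module $V_a$, and $\theta$ to $\theta^0_a$. The space of self-extensions $E((V,\mu),(V,\mu))$ maps onto $\Ext^1_{k[x]}(V_a,V_a)$, which is non-zero if $V_a\neq0$. As $Y_1$, $Y_0$ and $1_A$ have no self-extensions in the initial problem, (\ref{beta}) gives:
\begin{enumerate}
\item[$(P_2)$] $\Psi$ vanishes on $Y_1$, $Y_0$ and $1_A$.
\end{enumerate}
In particular, the indecomposable summands of $Y_1$ and $Y_0$ are vertices different from $a$. The cokernel functor is full, and the morphisms which it kills factor through sums of copies of $Y_1$ and $1_A$. Therefore:
\begin{enumerate}
\item[$(P_3)$] $\Psi$ induces a functor on the full subcategory of $A$-modules formed by the cokernels of the representations of the final problem.
\end{enumerate}

For a finite dimensional $\Lambda$-module $V$, let $\X(V)$ be the representation with $V$ at $a$ and $\mu=\omega\otimes x$. If the vertex $a$ stands for $f\colon P_1\to P_0$, then $\X(V)$ stands for $f\otimes1+\omega\otimes x\colon P_1\otimes V\to P_0\otimes V$. Let $X(V)$ be its cokernel. We have $\Psi X(V)=V$, and a morphism $X(V)\to X(V')$ is invertible as soon as its image under $\Psi$ is. So, if $V$ is indecomposable, then $X(V)$ is indecomposable and $\X(V)$ is its minimal presentation.

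\section{Coverings whose group is a $p$-group}

From now on we use the following hypothesis.
\begin{enumerate}
\item[$(T)$] $R$ is tame and, if $p=2$, so is $R/C$ for every subgroup $C\subseteq G$ of order $2$.
\end{enumerate}
In this section $p>0$, the group $G$ is a finite $p$-group, and $(T)$ holds. We keep the notation of Section~3. The order $q$ of $g$ is a power of $p$. The next lemma is the heart of the proof.

\begin{lem}\label{key}
For every finite dimensional $\Lambda$-module $V$, we have $E(Y_1,\X(V))=0$ and $E(\X(V),Y_0)=0$.
\end{lem}
\begin{proof}
The functor $\Hom_A(-,A)$ replaces each problem by the opposite one and exchanges the two assertions. So it suffices to prove that $E(y,\X(V))=0$ when $y$ is a vertex standing for a morphism $P\to0$. We have $E(y,\X(V))=Q\otimes_\Lambda V$, where $Q$ is the cokernel of
\[\Gamma(y,a)\otimes\Lambda\to\M(y,a)\otimes\Lambda,\qquad\alpha\otimes1\mapsto d\alpha\otimes1+\omega\alpha\otimes x.\]
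Suppose that $Q\neq0$. Then $Q\neq(x-\zeta)Q$ for some $\zeta\neq0$. Put $u=x^q-\zeta^q=(x-\zeta)^q$ and $D=\Lambda/(u)$.

Give $\alpha\otimes x^i$ the degree $g^{-i}\deg\alpha$. Then $Q/uQ$ is a non-zero graded $D$-module. The non-zero homogeneous elements of $D$ are invertible. So every non-zero homogeneous element of a graded $D$-module belongs to a basis. Let $\M^0=\M$ and $\M^{j+1}=J\M^j+\M^jJ$. Take the first $j$ such that $\M^{j+1}(y,a)$ does not generate $Q/uQ$. We obtain a homogeneous element $b\in\M^j(y,a)$ and a linear map $\varepsilon\colon\M(y,a)\to D$ such that
\[\varepsilon(b)=1,\qquad\varepsilon\big(J(a,a)b+bJ(y,y)\big)=0,\qquad\varepsilon(d\alpha)+x\,\varepsilon(\omega\alpha)=0\quad\text{for }\alpha\in\Gamma(y,a).\]

Given a $k[x]$-module $V$ and a linear map $\varphi\colon W\to V$, let $\X(V,\varphi)$ be the representation with $V$ at $a$, with $W$ at $y$, and with $\mu=\omega\otimes x+b\otimes\varphi$. Let $\theta\colon\X(V,\varphi)\to\X(V',\varphi')$ be a morphism. Read the $(a,a)$-component of $\delta\theta=0$ modulo $\M'$, and apply $\varepsilon$ to its $(y,a)$-component. This gives
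\begin{equation}\label{inv}
\theta^0_a\,x=x\,\theta^0_a,\qquad\theta_a^0\,\varphi\equiv\varphi'\,\theta^0_y\pmod{uV'}.
\end{equation}

\medskip\noindent\emph{First case: $q\geqslant3$.} Let $V^\circ=\bigoplus_{r=1}^3(k[u]/(u^r))^{2s}$ and $V=\Lambda\otimes_{k[x^{\pm q}]}V^\circ$, with $x^i\otimes V^\circ$ in degree $g^i$. The graded automorphisms of $V$ are the automorphisms of $V^\circ$. They act on $V^\circ/uV^\circ=k^{6s}$ through a block triangular group of dimension $24s^2$. Fix a linear section $k^{6s}\subseteq V^\circ$.

Let $W=W_0\oplus W_1\oplus W_2$ with $W_i=k^{3s}$. Given linear maps $\varphi_i\colon W_i\to k^{6s}$, let $\varphi$ be equal to $x^i\otimes\varphi_i$ on $W_i$. Place $W_i$ in the degree for which $\X(V,\varphi)$ is graded. These three degrees are distinct, because $q\geqslant3$. We get a family of morphisms between projective $R$-modules of dimension $O(s)$, indexed by a space of dimension $54s^2$. By (\ref{inv}), isomorphic members are conjugate under a group of dimension $24s^2+3\cdot9s^2=51s^2$. For large $s$, this contradicts Lemma~\ref{count} applied to $R$.

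\medskip\noindent\emph{Second case: $q=2$.} We replace $V$ by truncations of a free $k[x]$-module. Let $m=30$, and choose integers $n_1,\ldots,n_m$ such that
\[n_i>n_{i+1}+l+1,\qquad n_m>l+2+m(l+1)\dim\Gamma.\]
Let $V=k[x]^m$, with basis $(e_i)$. Let $V(j)$ be the span of the $x^ne_i$ with $n\leqslant n_i-j$. Let $W=k^m\subseteq V$. For a lower triangular matrix $\psi\in M_m(k)$, put $\varphi_\psi=1+(x-\zeta)\psi\colon W\to V$, and consider
\[M_\psi=\big(f\otimes1+\omega\otimes x,\ b\otimes\varphi_\psi\big)\colon\ (P_1\otimes V(1))\oplus(P\otimes W)\longrightarrow P_0\otimes V(0).\]
After a shift of $P$, all the degrees which occur lie in $\langle g\rangle$. So $M_\psi$ comes from a morphism between projective modules over the tame algebra $R/\langle g\rangle$. We regard it as such. Morphisms over $R/\langle g\rangle$ are particular morphisms over $A$.

\emph{Symbols.} Let $\theta\colon M_\psi\to M_{\psi'}$ be a morphism. Its restriction to $V(1)\oplus W$ is a matrix with entries in $\Gamma_0$, and $d\theta=\theta\mu-\mu'\theta$ holds on $V(2)\oplus W$. Here $\mu=\omega\otimes x+b\otimes\varphi_\psi$ and $\mu'=\omega\otimes x+b\otimes\varphi_{\psi'}$. Suppose that $j<l$ and that the entries of $\theta$ on $V(j+1)\oplus W$ lie in $\Gamma_j$. Then those of $\theta\mu-\mu'\theta$ on $V(j+2)\oplus W$ lie in $\M_{j+1}$. By $(P_1)$, those of $\theta$ on $V(j+2)\oplus W$ lie in $\Gamma_{j+1}$.

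By induction, $\theta$ has entries in $\Gamma$ on $V(l+1)\oplus W$, and the computation leading to (\ref{inv}) is valid on $V(l+2)\oplus W$. So $\theta^0_a$ is given on $V(l+1)$ by a matrix $\sigma(\theta)\in M_m(k[x])$, which we call the \emph{symbol} of $\theta$. It satisfies
\begin{equation}\label{symb}
\sigma(\theta)\,\varphi_\psi\equiv\varphi_{\psi'}\,\theta^0_y\pmod{(x-\zeta)^2}.
\end{equation}
The symbol maps $V(l+1)$ into $V(0)$. So its $(j,i)$-entry has degree at most $n_j-n_i+l+1$, which is negative for $j>i$. Hence $\sigma(\theta)$ is upper triangular.

We claim that $\sigma(\theta'\theta)=\sigma(\theta')\sigma(\theta)$. On $V(l+1)$, write $\theta=\sum\alpha_h\otimes\theta_h$, where $(\alpha_h)$ is a basis of $\Gamma$ containing the $1_c$ and a basis of $J$. The vectors $v$ such that every $\theta_h(v)$ lies in $V(l+1)\oplus W$ form a subspace of codimension at most $m(l+1)\dim\Gamma$. For each $i$, this subspace contains a non-zero polynomial multiple $v$ of $e_i$, by the choice of $n_m$. On such a vector, $\theta'\theta$ is computed inside $\Gamma$, so $\sigma(\theta'\theta)v=\sigma(\theta')\sigma(\theta)v$. This proves the claim.

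\emph{Cores.} Call a direct summand of $M_\psi$ a core of $\psi$ if it is the image of an idempotent with symbol $1$. This is a constructible relation. In a complete family of primitive orthogonal idempotents of $M_\psi$, at most $m$ have a non-zero symbol. So $\psi$ has a core with at most $m$ indecomposable summands.

Let $\mathfrak n\subseteq\mathfrak b$ be the spaces of strictly upper triangular and of upper triangular matrices. Let $\mathsf B$ be the group of units of $\mathfrak b$. If $\psi$ and $\psi'$ have isomorphic cores, then some $\theta\colon M_\psi\to M_{\psi'}$ has an invertible symbol. The diagonal of this symbol is constant. So $\sigma(\theta)\equiv h+(x-\zeta)h'$ modulo $(x-\zeta)^2$, with $h\in\mathsf B$ and $h'\in\mathfrak n$. Then (\ref{symb}) gives $\theta_y^0=h$ and $h'+h\psi=\psi'h$. Thus $\psi$ and $\psi'$ lie in the same $\mathsf B$-orbit of $M_m(k)/\mathfrak n=\mathfrak b^*$. We identify this space with that of the lower triangular matrices.

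\emph{The count.} For $v\in\mathfrak b$, the kernels of $\mathrm{ad}\,v$ on $\mathfrak b$ and on $\mathfrak b^*$ have the same dimension. So $\{(v,\psi)\in\mathfrak b\times\mathfrak b^*\mid[v,\psi]=0\}$ has the same dimension as the variety of commuting pairs in $\mathfrak b$. This dimension is at least $500$. Indeed, the pairs of strictly block upper triangular matrices with three blocks of size $10$ depend on $600$ coordinates, and they commute under $100$ equations.

So there is $c$ such that the set $T$ of those $\psi$ for which $\mathfrak b_\psi=\{v\in\mathfrak b\mid[v,\psi]\in\mathfrak n\}$ has dimension $c$ satisfies $\dim T\geqslant500-c$. The stabiliser of $\psi$ in $\mathsf B$ is a non-empty open subset of $\mathfrak b_\psi$. So the orbits in $T$ have dimension $465-c$. Lemma~\ref{count}, applied to $R/\langle g\rangle$, gives $500-c\leqslant465-c+30$. This is absurd.
\end{proof}

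Let $\lambda$ be as in Proposition~\ref{reduce}. Put $J_r=\Lambda/(x-\lambda)^r$ and $X_r=X(J_r)$. For a finite dimensional $k[x^{\pm q}]$-module $V^\circ$, the $\Lambda$-module $\Lambda\otimes_{k[x^{\pm q}]}V^\circ$ is graded as above. So its image under $X$ is the push-down of an $R$-module, which we denote by $\widetilde X(V^\circ)$. If $V^\circ$ is indecomposable, then so is $\widetilde X(V^\circ)$. Its stabiliser is exactly $\langle g\rangle$, because multiplication by $x$ is invertible and $\Psi$ preserves degrees.

\begin{lem}\label{family}
\begin{enumerate}
\item[(a)] The functor $X$ is exact, and $\dim\tau X_1=\dim X_1\leqslant\dim Z$.
\item[(b)] The sequence $\kappa\colon0\to X_1\to X_2\to X_1\to0$ does not split over $A$, but it splits over $R$.
\item[(c)] If $q$ divides $r$, then $X_r$ is a push-down. The push-down of an atom of any $X_r$ is some $X_s$. The supports of the atoms of the $X_r$ form one $G$-orbit.
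\item[(d)] The atoms of $X_r$ are pairwise non-isomorphic and all of the same dimension if and only if $r=1$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\mathbf M$ be a minimal presentation of a module $M$. Then $\dim M=\dim E_0(Y_1,\mathbf M)$ and $\dim\tau M=\dim E_0(\mathbf M,Y_0)$. By (\ref{beta}) and Lemma~\ref{key},
\[\dim X(V)=\beta(Y_1,a)\dim V,\qquad\dim\tau X(V)=\beta(a,Y_0)\dim V.\]
So the right exact functor $X$ is exact. The presentation of $Z$ is non-zero at $a$ and $\beta\geqslant0$, so (\ref{beta}) also gives $\dim Z\geqslant\beta(Y_1,a)=\dim X_1$. The $R$-modules $\widetilde X(V^\circ)$ with $\dim V^\circ=1$ form an infinite family of pairwise non-isomorphic indecomposables of the same dimension. Since $R$ is tame, one of them is $\tau$-invariant. Hence $\beta(Y_1,a)=\beta(a,Y_0)$, and (a) follows.

The $R$-module underlying $X(V)$ is obtained by applying $X$ to the graded $\Lambda$-module $V\otimes kG$, in which $x(v\otimes h)=xv\otimes gh$. The map $x^i\otimes v\mapsto x^iv\otimes g^ih$ identifies a shift of $\Lambda\otimes_{k[x^{\pm q}]}V$ with the part lying over the coset $\langle g\rangle h$. So, naturally in $V$,
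\[\Res_1X(V)\simeq\bigoplus_{\gamma\in G/\langle g\rangle}\gamma\widetilde X(V).\]
Now $x^q-\lambda^q=(x-\lambda)^q$. So the $k[x^{\pm q}]$-module $J_r$ is a sum of $\min(r,q)$ Jordan blocks with eigenvalue $\lambda^q$, and $J_2$ is semisimple. Also, $\Lambda\otimes_{k[x^{\pm q}]}-$ sends the block of size $s$ to $J_{qs}$. Since $\widetilde X$ is exact and $\Psi(\kappa)$ does not split, (b), (c) and (d) follow.
\end{proof}

\begin{lem}\label{tube}
Assume that $\kappa$ is almost split.
\begin{enumerate}
\item[(a)] If $M$ has no direct summand $X_s$ with $s\leqslant r$, then every morphism $X_r\to M$ extends to $X_{r+1}$, and every morphism $M\to X_r$ lifts to $X_{r+1}$.
\item[(b)] The modules $X_r$ form a homogeneous tube of the Auslander--Reiten quiver of $A$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $\kappa_r$ be the class of $0\to X_r\to X_{r+1}\to X_1\to0$, and let $\pi\colon X_r\to X_1$ be the projection, so that $\pi_*\kappa_r=\kappa$. Suppose that $\varphi\colon X_r\to M$ does not extend to $X_{r+1}$, that is, $\varphi_*\kappa_r\neq0$. As $\kappa$ is almost split, there is $\psi\colon M\to X_1$ with $(\psi\varphi)_*\kappa_r=\kappa$. Then $\psi\varphi-\pi$ extends to $X_{r+1}$. Every morphism $J_{r+1}\to J_1$ vanishes on $J_r$, so
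\begin{equation}\label{top}
\Psi(\psi\varphi)=\Psi(\pi)\neq0.
\end{equation}

We prove the two assertions of (a) together, by induction on $r$. By the induction hypothesis, $\psi$ lifts to $\psi'\colon M\to X_r$. By (\ref{top}), $\Psi(\psi'\varphi)$ is invertible. So $\varphi$ is a split monomorphism, which is excluded. The assertion on liftings is dual.

For (b), we show that the non-split sequence $0\to X_r\to X_{r+1}\oplus X_{r-1}\to X_r\to0$ is almost split. Let $\varphi\colon X_r\to M$ be a non-isomorphism, with $M$ indecomposable. If $M$ is not one of the $X_s$, apply (a). If $M=X_s$, then $\Psi(\varphi)$ factors through $J_{r+1}\oplus J_{r-1}$. After subtracting $X(\Psi(\varphi))$, we may assume that $\Psi(\varphi)=0$. Then (\ref{top}) is impossible, so $\varphi$ extends to $X_{r+1}$.
\end{proof}

\begin{prop}\label{pgroup}
Let $Z$ be an indecomposable $A$-module which is not ordinary. Then the modules $X_r$ attached to $Z$ form a homogeneous tube, and $Z$ is one of them.
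\end{prop}
\begin{proof}
We argue by induction on $\dim Z$. First we show that $\varphi_*\kappa=0$ for every morphism $\varphi\colon X_1\to Y$ with $Y$ indecomposable and $\dim Y<\dim X_1$.

By adjunction and Lemma~\ref{family}(b), we have $\varphi_*\kappa=0$ for every morphism $\varphi$ from $X_1$ to a push-down. So assume that $Y$ is not ordinary. As $\dim Y<\dim Z$, the induction hypothesis gives $Y\simeq X'_r$, where $(X'_s)$ is the tube attached to $Y$. The module $X_1$ is not $X'_1$, which is smaller. It is not $X_s'$ with $s\geqslant2$, by Lemma~\ref{family}(d). So, by Lemma~\ref{tube}(a), every morphism $X_1\to X'_{s-r}$ lifts to $X'_s$. Hence $\Ext^1(X_1,X'_r)\to\Ext^1(X_1,X'_s)$ is injective for all $s>r$. Choosing $s$ such that $X'_s$ is a push-down, we get $\varphi_*\kappa=0$.

Since $\kappa\neq0$, the almost split sequence ending at $X_1$ is $\varphi_*\kappa$ for some $\varphi\colon X_1\to\tau X_1$. By the above, $\varphi$ does not factor through a module of dimension less than $\dim X_1$. So it is injective, and it is bijective by Lemma~\ref{family}(a). Thus $\kappa$ is almost split, and Lemma~\ref{tube} applies.

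Let $(V,\mu)$ be the presentation of $Z$. Choose $v\in V_a$ outside $(x-\lambda)V_a$. Add to $V_a$ a new basis vector $v'$, and add to $\mu$ the term $\omega\otimes(v'\mapsto\lambda v'+v)$. Let $Z'$ be the cokernel of the resulting representation. There are morphisms $Z\to Z'\to X_1$ whose image under $\Psi$ is a non-split short exact sequence. So $Z'\to X_1$ is not a retraction, and it factors through some $\eta\colon Z'\to X_2$.

Suppose that $Z$ is not in the tube. By Lemma~\ref{tube}(a), the composition $Z\to Z'\to X_2$ lifts to all the $X_r$. A morphism from the finite dimensional module $\Psi(Z)$ to $J_2$ which lifts to all the $J_r$ is zero. So $\Psi(\eta)$ induces a section of $J_2\to J_1$, which is absurd.
\end{proof}

\begin{cor}\label{corp}
\begin{enumerate}
\item[(a)] Each indecomposable $A$-module is induced from a cyclic subgroup, and the supports of its atoms form one $G$-orbit.
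\item[(b)] Only countably many indecomposable $A$-modules have a given atom $B$.
\item[(c)] If an indecomposable $R$-module $B$ is fixed by an element of order $p$, then $\tau B\simeq B$.
\end{enumerate}
\end{cor}
\begin{proof}
The presentation $\X(V)$ only involves degrees in $\langle g\rangle$, so $X(V)$ is induced from $R/\langle g\rangle$. With Lemma~\ref{family}(c), this gives (a). An indecomposable module with atom $B$ either is $\Ind B$ or lies in the same tube as $\Ind B$, whence (b). For (c), we may assume that $G$ is generated by the given element. The summands of $\Ind B$ are not ordinary, so $\Ind B$ is some $X_s$. Then $\Ind\tau B\simeq\Ind B$. Hence $\tau B$ is a translate of $B$, and so it is isomorphic to $B$.
\end{proof}

The corollary is obvious for the trivial group, in any characteristic.

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}

The group $G$ is again arbitrary. If $A$ is tame, then $(T)$ holds by Lemma~\ref{up}. From now on we assume $(T)$. It is inherited by every finite full subcategory which is stable under a finite subgroup.

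\begin{lem}\label{notorsion}
An indecomposable $R$-module $L$ with infinite support is not fixed by an element of order $p$.
\end{lem}
\begin{proof}
Suppose that $\sigma$ has order $p$ and fixes $L$. Choose finite $\sigma$-stable sets $W_0\subseteq W$ to which Lemma~\ref{local}(b) applies. Let $B$ be the indecomposable summand of $L|_W$ which is non-zero on $W_0$. It is fixed by $\sigma$. Let $W'$ be the set of objects at distance at most $2$ from $W$.

Read a minimal projective presentation $P_1\to P_0$ of $B$ over $W'$, and let $B'$ be its cokernel. Then $B'|_W=B$, and $\Hom(B',N)=\Hom(B,N|_W)$ for every $W'$-module $N$. So $B'$ is indecomposable and fixed by $\sigma$. By Corollary~\ref{corp}(c), $B'\simeq\tau B'$. Hence $B'$ is the kernel of a morphism between injective modules attached to objects of $W$, and so $\Hom(N,B')=\Hom(N|_W,B)$ as well. Therefore $B'$ is a direct summand of $L|_{W'}$. Its support lies within distance $1$ of $W$, so it extends by zero to a finite direct summand of $L$. This is absurd.
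\end{proof}

\begin{prop}\label{structure}
Let $B$ be an atom of an $A$-module, and let $M$ run through the indecomposable $A$-modules which have $B$ as an atom.
\begin{enumerate}
\item[(a)] If $B$ is finite, there are only countably many $M$ up to isomorphism. Each is a direct summand of a module induced from a subgroup which is trivial or a cyclic $p$-group.
\item[(b)] If $B$ is infinite, there are an infinite cyclic subgroup $U$ and a structure of finite $R/U$-module on $B$ such that each $M$ is a direct summand of $\Ind_U(B\otimes\Lambda/(x-\lambda)^r)$, for some $\lambda\neq0$ and some $r$.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Let $S$ be the support of $B$. Its stabiliser $H$ is finite, because $G$ acts freely. Let $P$ be a Sylow $p$-subgroup of $H$ (with $P=1$ if $p=0$). Let $W$ consist of $S$ and its neighbours. Decompose $(\Res_PM)|_W$ into indecomposable $W/P$-modules, and let $X$ be the sum of those which have an atom with support $S$. By Corollary~\ref{corp}(a), all the atoms of $X$ have support $S$. So $X$ extends by zero to a non-zero direct summand of $\Res_PM$, and the complement has no atom with support $S$.

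Apply Lemma~\ref{average} to the set $\mathcal S$ of the indecomposables with support $S$. It shows that $M$ is a direct summand of $\Ind_PX'$, for some indecomposable summand $X'$ of $X$. Some $H$-translate of $B$ is an atom of $X'$. We conclude by Corollary~\ref{corp}(a) and (b).

(b) Let $H$ be the stabiliser of $B$. By Proposition~\ref{vc} it is virtually infinite cyclic. So it has a finite normal subgroup $F$ such that $H/F$ is infinite cyclic or infinite dihedral (\cite{SW}). In the first case $H$ has an infinite cyclic subgroup $U$ of index $|F|$. In the second case it has one of index $2|F|$, and it also has a subgroup of order $2|F|$. By Lemma~\ref{notorsion}, the index $[H:U]$ is non-zero in $k$ in both cases. We conclude by Proposition~\ref{line} and Lemma~\ref{average}, with $\mathcal S=\{B\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm1}]
It remains to deduce from $(T)$ that $A$ is tame. Suppose that $A$ is wild. Then there is an algebraic family $(M_t)_{t\in k^3}$ of pairwise non-isomorphic indecomposable $A$-modules.

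Let $K$ be an algebraically closed extension of $k$ of uncountable transcendence degree. All the subfields below are algebraically closed and contain $k$. The stated properties of the family are first order, and so is the fact that given bimodules parametrise the indecomposables of a given dimension. So they persist over $K$. In particular $(T)$ holds over $K$. Moreover, over a finite subcategory of $R\otimes K$, each indecomposable module is defined over a subfield of transcendence degree at most $1$. Fix $t\in K^3$ with algebraically independent coordinates, and let $B$ be an atom of $M_t$.

We claim that there is a subfield $K'$, of transcendence degree at most $1$, such that $B$ is isomorphic to all its conjugates under $\Aut(K/K')$. By Lemma~\ref{local}(b), each finite restriction $B|_W$ is the restriction of an indecomposable module over a finite subcategory. So it is defined over a subfield $K_W$ of transcendence degree at most $1$. If all the $B|_W$ are defined over $k$, take $K'=k$. Otherwise choose $W_0$ such that $B|_{W_0}$ is not defined over $k$, and take $K'=K_{W_0}$.

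Two distinct subfields of transcendence degree $1$ are algebraically independent. So a module defined over both is defined over $k$, as one sees by specialising one of the two parameters. Therefore $K_W=K'$ for all $W\supseteq W_0$. In both cases, the claim now follows from Lemma~\ref{local}(c).

By Proposition~\ref{structure}, there is a subfield $K''\supseteq K'$ of countable transcendence degree with the following property: each indecomposable $A\otimes K$-module with atom $B$ is defined over the algebraic closure of $K''(\lambda)$, for some $\lambda\in K$. The point $t$ has transcendence degree at least $2$ over $K'$. So there is $\gamma\in\Aut(K/K')$ such that $\gamma t$ has transcendence degree at least $2$ over $K''$.

By the claim, $B$ is an atom of the conjugate $M_{\gamma t}$ of $M_t$. So, for some $\lambda$, the isomorphism class of $M_{\gamma t}$ is fixed by every automorphism of $K$ over the algebraic closure of $K''(\lambda)$. As the members of the family are pairwise non-isomorphic, $\gamma t$ is fixed by these automorphisms too. Hence $\gamma t$ is algebraic over $K''(\lambda)$, a contradiction.
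\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Assertion $(i)$ follows from Proposition~\ref{structure}. For $(ii)$, apply Corollary~\ref{corp}(c) to the group generated by the given element, acting on the set of objects at distance at most $2$ from the support of $B$. The translate $\tau B$ is the same over this subcategory as over $R$.
\end{proof}

The following example, essentially that of \cite{GP}, shows that the condition on the subgroups of order $2$ cannot be removed.

\begin{ex}\label{exGP}
Let $p=2$. Let $Q$ be the quiver $1\rightrightarrows2\rightrightarrows3$, with arrows $a,b\colon1\to2$ and $a',b'\colon2\to3$. Let $A=kQ/I$, where $I=\langle a'a+b'b,\ a'b+b'a\rangle$. Then $\pi_1(Q,I)\simeq\mathbb Z/2\mathbb Z$. The universal cover is the incidence algebra of the poset with three levels of two elements each. It is skew-gentle, hence tame, whereas $A$ is wild.

Now use the arrows $a$, $c=a+b$, $a'$ and $c'=a'+b'$. The ideal becomes $\langle c'c,\ c'a+a'c\rangle$, and the fundamental group becomes $\mathbb Z$. By Theorem~\ref{thm1}, the universal cover of this second presentation is wild. So, in characteristic $2$, the representation type of the universal cover does depend on the presentation.
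\end{ex}

\end{document}
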